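# Universality of Johansen's cointegration test

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johansen's likelihood ratio test for cointegration is built from the largest canonical correlations between the increments and the lagged levels of an $N$-dimensional time series. We find their joint law for a random walk whose length $T$ is proportional to $N$. The limit is the Airy$_1$ point process if and only if the standardized innovations satisfy $s^3\,\mathbb P(|\xi|>s)\to0$. This holds for any fixed lag order and any bounded number of deterministic regressors that include an intercept. Such a limit was previously known for a modified statistic with Gaussian innovations. The proof is a Green function comparison in which one whole time series is replaced at each step. It relies on a local law at the spectral edge, which we obtain by adding the series one at a time.

## 1. Introduction

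We study Johansen's test [13, 14] when the number of time series is comparable to their length. Fix an integer $k\ge1$, and let $X_{1-k},\dots,X_T\in\mathbb R^N$ be observations of a random walk,
$$\Delta X_t:=X_t-X_{t-1}=\mu+\Lambda(\xi_{1t},\dots,\xi_{Nt})^\top .\tag{1.1}$$
The matrix $\Lambda$ is invertible and $X_{1-k}$ is arbitrary. The $\xi_{it}$ are independent copies of a fixed variable $\xi$ with $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$. The relevant tail condition will be
$$\lim_{s\to\infty}s^3\,\mathbb P(|\xi|>s)=0.\tag{1.2}$$
We let $N\to\infty$ with $k+1+\vartheta\le T/N\le\vartheta^{-1}$ for a constant $\vartheta>0$.

The test regresses $\Delta X_t$, $1\le t\le T$, on $X_{t-1}$, on $k-1$ lagged increments and on deterministic terms. Let $\mathcal D_0\subset\mathcal D_1\subset\mathbb R^T$ be deterministic subspaces of bounded dimension. The first is spanned by the unrestricted terms, and the second by all terms, restricted or not. We assume that $\mathcal D_1$ contains the constants. If $\mu\neq0$, we also assume that $\mathcal D_0$ contains the constants and $\mathcal D_1$ the linear trend.

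Write $\operatorname{sp}(\cdot)$ for the subspace of $\mathbb R^T$ spanned by the coordinate series of its arguments, and put
$$Z=\mathcal D_0+\operatorname{sp}(\Delta X_{t-1},\dots,\Delta X_{t-k+1}),\qquad U_0=Z+\operatorname{sp}(\Delta X_t),\qquad U_1=Z+\mathcal D_1+\operatorname{sp}(X_{t-1}).$$
*Johansen's eigenvalues* $\lambda_1\ge\lambda_2\ge\cdots$ are the squared cosines of the principal angles between $U_0\ominus Z$ and $U_1\ominus Z$. The likelihood ratio statistic for no cointegration against at most $r$ cointegrating relations is $-T\sum_{i\le r}\log(1-\lambda_i)$.

This is the standard cointegration test in econometrics. Its classical critical values are derived for fixed $N$, and they lead to severe over-rejection when $N/T$ is not small [18]. A valid test in our regime requires the fluctuations of the largest $\lambda_i$.

### 1.1. Review of previous work

Onatski and Wang showed that the empirical distribution of the $\lambda_i$ approaches a Wachter law [18]. In a basic Gaussian model they also proved that the extreme eigenvalues converge to the edges of its support [19].

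Bykhovskaya and Gorin obtained fluctuations, first for $k=1$ [2] and then for all $k$ [3]. They use *modified eigenvalues* $\widetilde\lambda_i$, defined as above with three changes:

- $\mathcal D_0=\mathcal D_1$ consists of the constants;
- lags are taken modulo $T$;
- $X_{t-1}$ is replaced by $\widetilde X_t=X_{t-1}-\frac{t-1}T(X_T-X_0)$.

For Gaussian $\xi$ they couple the $\widetilde\lambda_i$ to a Jacobi ensemble with error $N^{-1+\varepsilon}$. The edge of that ensemble is described in [11, 15]. Set
$$\gamma=\frac N{T-(k-1)N},\qquad\lambda_\pm=\frac{\gamma(\sqrt2\pm\sqrt{1-\gamma})^2}{(1+\gamma)^2},\qquad\sigma_N=\Big(\frac{N(1+\gamma)\sqrt{\lambda_+-\lambda_-}}{2\gamma\lambda_+(1-\lambda_+)}\Big)^{2/3}.$$
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, so that $\mathfrak a_1$ has the GOE Tracy–Widom law. We shall use their result in the following form.

**Theorem A** ([2, 3]). *If $\xi$ is Gaussian, then $(\sigma_N(\widetilde\lambda_i-\lambda_+))_{i\le r}$ converges in law to $(\mathfrak a_i)_{i\le r}$ for each fixed $r$.*

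Their coupling uses rotation invariance and the cyclic structure. The extension to non-Gaussian innovations was conjectured in [2] on the basis of simulations. To our knowledge, the fluctuations of the unmodified eigenvalues were unknown even for Gaussian innovations.

For canonical correlations between two *independent* samples, edge universality is proved in [10, 24]. For sample covariance matrices it was proved by Pillai and Yin [20], and it has recently been extended to observations with concentrated quadratic forms [4]; see also [7]. These results do not apply here, because both subspaces are built from the same innovations. For Wigner and covariance matrices, the necessary and sufficient tail condition is $s^4\mathbb P(|\xi|>s)\to0$ [16, 5]. Condition (1.2) is known to govern the central limit theorem for linear statistics of sample correlation matrices [17].

### 1.2. Our key results

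**Theorem 1.1** (Universality of the largest eigenvalues). *Assume (1.2). For each fixed $r$,*
$$\big(\sigma_N(\lambda_i-\lambda_+)\big)_{i\le r}\ \Longrightarrow\ (\mathfrak a_i)_{i\le r}.$$
*The same holds for the $\widetilde\lambda_i$, with arbitrary drift $\mu$.*

**Corollary 1.2.** *Under (1.2),*
$$(1-\lambda_+)\,\sigma_N\Big(r\log(1-\lambda_+)-\sum_{i\le r}\log(1-\lambda_i)\Big)\ \Longrightarrow\ \mathfrak a_1+\dots+\mathfrak a_r .$$

**Theorem 1.3** (Necessity of the tail condition). *If (1.2) fails, then $\limsup_N\mathbb P(\lambda_1>\lambda)>0$ for every $\lambda<1$.*

Since $\lambda_+$ stays away from $1$, the Tracy–Widom limit for $\lambda_1$ is equivalent to (1.2).

**Remark 1.4.** The fourth moment may be infinite. One innovation of size $\sqrt T$ is harmless, because the test is invariant under rescaling of each series. Two sufficiently large innovations of this order, in different series and exactly $k$ periods apart, create a spurious cointegrating relation. There are about $N^3$ possible positions for such a pair, which explains the exponent in (1.2).

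### 1.3. Main ideas

The central idea comes from Pillai and Yin [20]. One replaces a whole independent vector at a time, and expands the change in the eigenvalue count in quadratic forms of that vector. At the edge, the terms that depend on higher moments are negligible. A self-normalized version appears in [21].

Here the independent vectors are the innovation histories of the $N$ series. Each one enters the statistic through its lags and its partial sums. We pass to orthogonal complements, which replaces summation by the bounded difference operator. Each series then imposes $2k$ linear constraints on a fixed circulant matrix. Boundary effects and deterministic regressors add finitely many further constraints, and a sign argument shows that these cannot move the edge.

To prove the local law, we impose the constraints one series at a time and represent the remaining series by a deterministic term. This is a discrete form of the method of characteristics [12, 22]. As in [16], large entries are treated separately. We impose the series containing them first, while the Green function is still bounded in norm.

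### 1.4. Comments on other regimes

We do not treat the limits $T/N\to k+1$ and $T/N\to\infty$. As in Theorem A, the true coefficients of the lagged increments are zero, although the test estimates them. Tests without an intercept, and drifting data tested without a trend term, are not covered for the $\lambda_i$.

### 1.5. Organization of the paper

Section 2 contains the algebraic reduction and basic estimates. Section 3 states the local law. Theorems 1.1 and 1.3 are proved in Sections 4 and 5. The results of Section 3 are proved in Sections 6–8.

## 2. Preliminaries

Constants may depend on $k$, $\vartheta$, the bound on $\dim\mathcal D_1$ and the law of $\xi$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. An event has *overwhelming probability* if its complement has probability $O(N^{-K})$ for every $K$. We write $a\prec b$ if $|a|\le N^\varepsilon b$ with overwhelming probability for every $\varepsilon>0$.

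We use $|\cdot|$ for the norm of vectors and of matrices of bounded size. For large matrices, $\|\cdot\|$, $\|\cdot\|_{\rm HS}$, $\|\cdot\|_1$ and $\|\cdot\|_{\max}$ are the operator, Hilbert–Schmidt, trace and entrywise norms. We fix a sufficiently small absolute constant $\delta>0$. Condition (1.2) is assumed everywhere except in Section 5.

### 2.1. Reduction to a circle

The spaces $Z,U_0,U_1$ do not depend on $\Lambda$, $\mu$ or $X_{1-k}$, so we take $\Lambda=I$ and $\mu=X_{1-k}=0$. For the $\lambda_i$, arrange the times $2-k,\dots,T$ on a circle. For the $\widetilde\lambda_i$, use the times $1,\dots,T$. After Lemma 2.1, $T$ denotes the length of the circle. This changes $\lambda_+$ by $O(N^{-1})$.

Let $(Lx)_t=x_{t-1}$ be the cyclic shift and let $D=L-I$. We work with pairs $(f,h)$ of vectors on the circle. For a vector $x$, the bold letter $\mathbf x$ denotes the matrix with the $2k$ columns
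$$(L^jx,0),\quad(0,L^jx),\qquad0\le j<k.$$
Let $\xi_i=(\xi_{it})_t$ be the $i$th *row*, and put $V=\bigcap_i\ker\boldsymbol\xi_i^\top$.

A *design* is a deterministic subspace $E=E_f\oplus E_h$ with $DE_h\subset E_f$, whose two factors have bounded codimensions $r_f$ and $r_h$. For any real subspace $H=H_f\oplus H_h$, let $\alpha_i(H)$ be the eigenvalues of $P_{H_f}P_{DH_h}$ on $H_f$, where $P$ denotes orthogonal projection. Put $n_H(\lambda)=\#\{i:\alpha_i(H)<\lambda\}$.

**Lemma 2.1.** *There is a design $E$ such that, whenever $V\cap E$ has codimension $2kN$ in $E$,*
$$\#\{i:\lambda_i\ge\lambda\}=N+r_h-r_f-n_{V\cap E}(\lambda),\qquad0<\lambda<1.$$
*The same holds for the $\widetilde\lambda_i$ with $E_f=E_h=\mathbf 1^\perp$.*

*Proof.* Let $E_f$ consist of the $f\perp\mathcal D_0$ supported on $[1,T]$. Let $E_h$ consist of the $h$ supported on $[1,T-1]$ with $Dh\perp\mathcal D_1$. Since $\mathcal D_1$ contains the constants, $D$ maps $E_h$ bijectively onto $\mathcal D_1^\perp\subset E_f$. Summation by parts gives
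$$\sum_t(Dh)_tX_{i,t-1-j}=\langle h,L^j\xi_i\rangle .$$
As $U_1=\mathcal D_1+\operatorname{sp}(X_{t-1},\dots,X_{t-k})$, the space $H=V\cap E$ satisfies $H_f=U_0^\perp$ and $DH_h=U_1^\perp$.

The nonzero numbers $1-\alpha_i(H)$ are therefore the nonzero eigenvalues of $P_{U_1}P_{U_0^\perp}P_{U_1}$. This operator vanishes on $Z$. By the codimension assumption, $U_0\ominus Z$ has dimension $N$ and $U_1\ominus Z$ has dimension $N+r_h-r_f$. On the latter space the eigenvalues are $1-\lambda_1,\dots,1-\lambda_N$ and $r_h-r_f$ ones. This gives the formula.

For the modified eigenvalues, use that $D^\top\widetilde X_i-\xi_i$ is a constant vector. ∎

### 2.2. Green functions

Let $\Pi(f,h)=(f,0)$, and for $\operatorname{Im}z>0$ put
$$A(z)=\begin{pmatrix}-z&D\\D^\top&-D^\top D\end{pmatrix}.$$
The *inverse on $H$* of a matrix is the inverse of its compression to $H$, extended by zero. Let $G_H(z)$ be the inverse of $A(z)$ on $H$. It exists when $D$ is injective on $H_h$, and then $\Pi G_H\Pi$ is the resolvent of $P_{H_f}P_{DH_h}$ on $H_f$. It is complex symmetric, and $\operatorname{Im}G_H\ge0$.

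For an invertible complex symmetric matrix $\Gamma$ with $\operatorname{Im}\Gamma\ge0$, let $\operatorname{ind}\Gamma$ be $\pi^{-1}$ times the sum of the arguments of its eigenvalues, taken in $[0,\pi]$. For real $\Gamma$ this is the number of negative eigenvalues. The function $\operatorname{ind}$ extends smoothly to a neighbourhood of any invertible real symmetric matrix. Put
$$\Theta_H(\lambda+i\eta)=\sum_i\Big(\frac12+\frac1\pi\arctan\frac{\lambda-\alpha_i(H)}\eta\Big).$$

**Lemma 2.2** (Adding constraints). *Let $U$ be a real matrix whose columns have the form $(f,0)$ or $(0,h)$, with $j$ of the second kind. Suppose $\Gamma=U^\top G_HU$ is invertible, and let $H'=H\cap\ker U^\top$. Then the columns of $U$ impose independent constraints on $H$, and*
$$G_{H'}=G_H-G_HU\Gamma^{-1}U^\top G_H,\qquad\Theta_{H'}=\Theta_H+j-\operatorname{ind}\Gamma.\tag{2.1}$$

*Proof.* The first identity is the Schur complement formula, and it holds for any matrix in place of $A(z)$.

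The function $\operatorname{ind}$ is invariant under real congruence, and additive over a block and its Schur complement. Indeed, both statements hold modulo $2$ by taking determinants. They hold exactly by continuity on the convex set $\operatorname{Im}\Gamma>0$, and then on its boundary. Hence
$$\operatorname{ind}(G_H|_H)=\Theta_H+\dim H_h,\qquad\operatorname{ind}(G_H|_H)=\operatorname{ind}\Gamma+\operatorname{ind}(G_{H'}|_{H'}),$$
which gives the second identity. ∎

### 2.3. Light and heavy rows

We use three known estimates. Let $\zeta_t$ be independent centred variables with variance $O(N^{-1})$ and $|\zeta_t|\lesssim N^{-\delta}$.

- By [6, Lemma 3.8], $a^\top\zeta\prec N^{-\delta}\|a\|_{\max}+N^{-1/2}|a|$, and $\zeta^\top B\zeta-\mathbb E\zeta^\top B\zeta\prec N^{-\delta}\|B\|_{\max}+N^{-1}\|B\|_{\rm HS}$.
- By [1], a matrix of size $O(N)$ with such entries has norm $O(1)$ with overwhelming probability.
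- By Freedman's inequality [23], a martingale in dimension $N^{O(1)}$, with increments at most $b$ and total conditional variance at most $s^2$, is $\prec b+s$.

Call a row *heavy* if one of its entries exceeds $T^{1/2-\delta}$ in modulus. The expected number of heavy rows is $O(N^{1/2+3\delta})$. Only the directions of the rows matter. A *heavy vector* has the law of $\xi_1/|\xi_1|$ given that $\xi_1$ is heavy. A *light vector* has this law given that $\xi_1$ is not heavy, where $\xi$ may also be replaced by a Gaussian variable. Put $\nu=N^{-1/2-\delta}$.

**Lemma 2.3.** *Let $x$ be a light vector, and write $\bar B=T^{-1}\operatorname{Tr}B$. For deterministic $a$ and $B$,*
$$\|\mathbb Exx^\top-T^{-1}I\|\lesssim N^{-2+4\delta},\tag{2.2}$$
$$\mathbb E|x^\top Bx-\bar B|^2\lesssim N^{-2}\|B\|_{\rm HS}^2+\frac\nu N\sum_t|B_{tt}-\bar B|^2,\tag{2.3}$$
$$a^\top x\prec N^{-\delta}\|a\|_{\max}+N^{-1/2}|a|,\qquad x^\top Bx-\bar B\prec N^{-\delta}\|B\|_{\max}+N^{-1+2\delta}\|B\|_{\rm HS}.\tag{2.4}$$

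*Proof.* Write $x=\zeta/|\zeta|$, where the $\zeta_t$ are i.i.d. and scaled to have variance $1/T$. By (1.2), $\mathbb E|\zeta_t|^3\lesssim N^{-3/2}\log N$, and
$$|\zeta_t|\lesssim N^{-\delta},\quad|\mathbb E\zeta_t|\lesssim N^{-3/2+2\delta},\quad T\operatorname{Var}\zeta_t=1+O(N^{-1/2}),\quad\mathbb E\zeta_t^4\lesssim\nu/N.\tag{2.5}$$
In particular $|\zeta|\asymp1$ with overwhelming probability. Now $x^\top Bx-\bar B=\zeta^\top(B-\bar B)\zeta/|\zeta|^2$. After separating the mean of $\zeta$, we get (2.3) by computing the variance and (2.4) from [6].

For (2.2) we use $|\zeta|^{-2j}=\int_0^\infty s^{j-1}e^{-s|\zeta|^2}ds/(j-1)!$, as in [9]. Let $\mathbb E_s$ denote expectation under the law tilted by $e^{-s|\zeta|^2}$. For $s\le\log^2N$, the tilted entries are still i.i.d. and satisfy (2.5). For a homogeneous polynomial $P$ of degree $2j$, bounded by $N^{O(1)}$ on the unit sphere, we obtain
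$$\mathbb EP(x)=\int_0^{\log^2N}\frac{s^{j-1}e^{-s}}{(j-1)!}\big(1+O(N^{-1/2})\big)\,\mathbb E_sP(\zeta)\,ds+O(N^{-K}).\tag{2.6}$$
Thus $\mathbb Ex_1x_2=O(N^{-3+4\delta})$, and (2.2) follows by exchangeability. ∎

## 3. Local law at the edge

For a $2T\times2T$ matrix $B$ and a $2k\times2k$ matrix $X$, define
$$\langle B\rangle=\mathbb E\,\mathbf x^\top B\mathbf x,\qquad\mathcal S(X)=T\,\mathbb E\,\mathbf xX\mathbf x^\top,$$
where $x$ is any random vector with $\mathbb Exx^\top=I/T$. Both maps preserve positivity. They satisfy $\langle I\rangle=I$, $\mathcal S(I)=kI$ and
$$\operatorname{Tr}X\langle B\rangle=T^{-1}\operatorname{Tr}\mathcal S(X)B.\tag{3.1}$$
Let $[B]^2$ be $T^{-1}$ times the sum of the squared moduli of those entries of $B$ whose time indices are at cyclic distance less than $k$. Set
$$\rho=N^{-1/3+5\delta},\quad z_0=\lambda_++i\rho^2,\quad\eta_*=N^{-2/3-10\delta},\quad\psi=N^{-1/3+25\delta},\quad\chi=N^{-1/4+2\delta}.$$

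**Lemma 3.1** (The deterministic equation). *There are complex symmetric matrices $M$ and $g$, of sizes $2T$ and $2k$, with the following properties. We write $\Sigma=g^{-1}$.*

1. *The four blocks of $M$ are circulant, with exponentially decaying entries. Moreover $M^{-1}=A(z_0)+\frac NT\mathcal S(\Sigma)$ and $\langle M\rangle=g+O(e^{-cN})$.*
2. *$\|M\|+|g|+|\Sigma|\lesssim1$, and $\operatorname{Im}g\asymp\rho I$.*
3. *In norm, $M=M_++O(\rho)$ and $g=g_++O(\rho)$ with $M_+,g_+$ real. The form $M_+^{-1}$ is uniformly negative definite on $\{(f,0)\}$ and uniformly positive definite on $\{(Dh,h)\}$.*

Fix a small constant $c_1>0$. Let $Y=(y_1,\dots,y_m)$ be a family of unit vectors, and let $\mathbf Y=(\mathbf y_1,\dots,\mathbf y_m)$. We call $Y$ *admissible* if $m\le N^{1/2+4\delta}$ and
$$\|\mathbf Y^\top B\mathbf Y-I\otimes\langle B\rangle\|\le c_1,\qquad\|\mathbf Y^\top B\mathbf Y-I\otimes\langle B\rangle\|_{\rm HS}\le N^{5\delta}$$
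for $B=I$, $B=M$ and $B=M\mathcal S(X)M$, where $X$ runs over the matrix units. Every subfamily of an admissible family is admissible.

**Lemma 3.2** (Heavy rows). *With probability $1-o(1)$, the normalized heavy rows form an admissible family. A heavy vector $y$ satisfies*
$$\mathbb Eyy^\top=(T^{-1}-b)I+b\mathbf 1\mathbf 1^\top\ \text{ with }\ |b|\lesssim N^{-2},\qquad\mathbb E|\mathbf y^\top M\mathbf y-g|^2\lesssim N^{-1}.\tag{3.2}$$

Now let $Y$ be deterministic and admissible. Let $x_1,\dots,x_{n_*}$ be independent light vectors, where $m+n_*\in\{N-1,N\}$. Let $G_0$ be the inverse of $A(z_0)+\frac{n_*}T\mathcal S(\Sigma)$ on $\ker\mathbf Y^\top$.

**Lemma 3.3** (Initial data). *In operator norm,*
$$G_0=M-M\mathbf Y(\mathbf Y^\top M\mathbf Y)^{-1}\mathbf Y^\top M+O((m+1)/N).\tag{3.3}$$
*Moreover,*
$$\|G_0\|\lesssim1,\quad\|\operatorname{Im}G_0\|\lesssim\rho,\quad\|G_0-M\|_1\lesssim m+1,\quad[G_0-M]\lesssim\chi,\quad|\langle G_0\rangle-g|\lesssim N^{-3/4+7\delta}.$$
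*If $(Y,y)$ is also admissible, then $\mathbf y^\top G_0\mathbf y=g+O(c_1)$.*

**Theorem 3.4** (Local law). *Let $H=\ker\mathbf Y^\top\cap\bigcap_i\ker\mathbf x_i^\top$ and $G=G_H$. Let $\mathcal V$ be a deterministic set of $O(N)$ real unit vectors that contains the coordinate vectors. There is an event $\Omega$ of overwhelming probability on which $H$ has codimension $2k(m+n_*)$, $D$ is injective on $H_h$, and*
$$|v^\top(G-G_0)w|\lesssim N^{-\delta/2},\qquad[G-M]\lesssim\chi,\tag{3.4}$$
$$|\operatorname{Im}v^\top Gw|+N^{-1/2}|Gv|+|\langle G\rangle-g|\lesssim\psi,\tag{3.5}$$
$$\sum_i\frac{\rho^4}{|\alpha_i(H)-z_0|^2}\lesssim N^{15\delta}.\tag{3.6}$$
*Here $v,w\in\mathcal V$ and $G=G(z)$, with $|z-\lambda_+|\le\rho^2$ and $\operatorname{Im}z\ge\eta_*$. In addition,*
$$\mathbb E\,\mathbf 1_\Omega\,|v^\top(G-G_0)w|^2\lesssim\chi^2.\tag{3.7}$$

## 4. Universality of eigenvalues at the edge

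Throughout this section $\lambda=\lambda_++O(N^{-2/3})$ and $\ell=N^{-2/3-\delta}$. Define the smoothed count
$$\mathcal N_H(\lambda)=2\Theta_H(\lambda+i\eta_*)-\Theta_H(\lambda+2i\eta_*).$$
This combination cancels the leading tail of the arctangent. It counts over the whole spectrum, so we need no separate argument to exclude outliers.

**Lemma 4.1.** *Let $C(\lambda)=\#\{i:\lambda_i\ge\lambda\}$. With probability $1-o(1)$,*
$$C(\lambda+\ell)-o(1)\le N-\mathcal N_V(\lambda)\le C(\lambda-\ell)+o(1).$$
*The same holds for the $\widetilde\lambda_i$.*

*Proof.* Let $E$ be the design from Lemma 2.1. Let $U$ be an orthonormal basis of $E^\perp$, adapted to its two factors.

We have $E=\{(f,0):f\in E_f\}+\{(Dh,h):h\in E_h\}$. By Lemma 3.1(3) and the min–max principle, the compression of $M_+^{-1}$ to $E$ has a bounded inverse and exactly $T-r_f$ negative eigenvalues. Likewise, $M_+^{-1}$ has $T$ negative eigenvalues. So the Schur complement $(U^\top M_+U)^{-1}$ is bounded and has $r_f$ negative eigenvalues.

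Condition on the heavy rows $Y$ and apply Theorem 3.4. By (3.2), $\|\mathbf Y^\top MU\|_{\rm HS}\to0$ in probability. Hence (3.3) and (3.4) give $U^\top G_VU=U^\top M_+U+o(1)$ in probability. By Lemma 2.2, $V\cap E$ has codimension $2kN$ in $E$, and
$$\mathcal N_{V\cap E}(\lambda)=\mathcal N_V(\lambda)+r_h-r_f+o(1).$$

An eigenvalue $\alpha$ contributes $\frac12+\frac1\pi(2\arctan u-\arctan\frac u2)$ to $\mathcal N$, where $u=(\lambda-\alpha)/\eta_*$. This function of $u$ takes values in $[0,1]$ and equals $\mathbf 1_{u>0}+O(|u|^{-3})$. The bound (3.6) also holds for $V\cap E$, by interlacing. So the eigenvalues with $|\alpha-\lambda|\ge\ell$ give a total error $O((\eta_*/\ell)^3N^{15\delta})=o(1)$. Lemma 2.1 completes the proof. ∎

### 4.1. Green function comparison theorem

**Theorem 4.2.** *Let $F:\mathbb R^r\to\mathbb R$ be smooth, with $F$ and all its derivatives bounded. Let $\lambda^{(j)}=\lambda_++O(N^{-2/3})$. Then*
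$$\mathbb E\,F\big(\mathcal N_V(\lambda^{(1)})-N,\dots,\mathcal N_V(\lambda^{(r)})-N\big)$$
*differs by $o(1)$ from its value for Gaussian innovations.*

*Proof of Theorem 1.1.* Let $q:\mathbb R\to[0,1]$ be smooth, with $q=1$ on $(-\infty,-2/3]$ and $q=0$ on $[-1/3,\infty)$. By Lemma 4.1, up to $o(1)$,
$$\mathbb P\big(\lambda_j<\lambda^{(j)}-\ell,\ j\le r\big)\le\mathbb E\prod_{j\le r}q\big(N-\mathcal N_V(\lambda^{(j)})-j\big)\le\mathbb P\big(\lambda_j<\lambda^{(j)}+\ell,\ j\le r\big).$$
The same bounds hold for the $\widetilde\lambda_j$. Take $\lambda^{(j)}=\lambda_++s_j/\sigma_N$.

For Gaussian innovations, Theorem A shows that the middle term tends to $\mathbb P(\mathfrak a_j<s_j,\ j\le r)$. By Theorem 4.2 it has this limit for every $\xi$ satisfying (1.2). The limit is continuous in the $s_j$, and the theorem follows. Corollary 1.2 follows by Taylor expansion. ∎

*Proof of Theorem 4.2.* We write $a\lessapprox b$ for $a\lesssim N^{C\delta}b$ with an absolute constant $C$. All quantities are polynomially bounded on the event of Theorem 3.4, so we may discard events of probability $O(N^{-K})$.

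Condition on which rows are heavy. We first replace the light rows, and then the heavy rows, by Gaussian light vectors. A Gaussian row is not heavy with overwhelming probability, so this suffices.

At each step, let $G$ be the Green function of the $N-1$ rows that are not being replaced. It is evaluated at the $2r$ points $\lambda^{(j)}+i\eta_*$ and $\lambda^{(j)}+2i\eta_*$. By (2.1), the observable after adding a row $x$ is a function $\Phi(\Gamma)$ of the $2r$ matrices $\Gamma=\mathbf x^\top G\mathbf x$. In a fixed neighbourhood of $g_+$, this function has bounded derivatives and is constant on real matrices. Consequently,
$$\text{every derivative of $\Phi$ taken only in real directions is }O(|\operatorname{Im}\Gamma|).\tag{4.1}$$
Put $\Xi=\Gamma-\langle G\rangle$.

*Step 1: light rows.* Fix admissible heavy rows, and condition on a $G$ satisfying (3.4) and (3.5). Each real or imaginary part of an entry of $\Xi$ has the form $x^\top Bx$. Here $B$ is real, symmetric and traceless, and
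$$\|B\|_{\max}\lesssim1,\qquad\max_s\sum_tB_{st}^2\lessapprox N^{1/3},\qquad\sum_tB_{tt}^2\lessapprox N^{1/2}.\tag{4.2}$$
For imaginary parts we also have $\|B\|_{\max}\lessapprox N^{-1/3}$. By (2.4), $\Xi\prec N^{-\delta}$, and $|\operatorname{Im}\Xi|\lessapprox N^{-1/3}$ with overwhelming probability.

Let $\zeta$ have i.i.d. entries satisfying (2.5). Split $\zeta^\top B\zeta=Q_o+Q_d+Q_m$. The first two terms are the off-diagonal and diagonal parts of the form in $\zeta-\mathbb E\zeta$, and $Q_m$ contains the terms involving $\mathbb E\zeta$. From (4.2),
$$\|Q_d\|_{L^2}\lessapprox N^{-1/2},\qquad\|Q_m\|_{L^2}\lessapprox N^{-5/6},\qquad|\mathbb EQ_m|\lessapprox N^{-4/3}.$$
Decoupling and two applications of Rosenthal's inequality give
$$\mathbb EQ_o^4\lesssim\frac{\|B\|_{\rm HS}^4}{N^4}+\frac\nu{N^3}\sum_s\Big(\sum_tB_{st}^2\Big)^2+\frac{\nu^2}{N^2}\sum_{s,t}B_{st}^4\lessapprox N^{-4/3}.$$
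With overwhelming probability, $Q'=Q_d+Q_m$ is $O(1)$, and it is $\lessapprox N^{-1/3}$ for imaginary parts. In particular $\mathbb E|\Xi|^3\lessapprox N^{-1}$.

Expand $\Phi$ to third order around $\langle G\rangle$. By (4.1), the remainder has expectation $\lessapprox N^{-1/3}\mathbb E|\Xi|^3\lessapprox N^{-4/3}$. Each nonconstant monomial either contains an imaginary part or has a coefficient $\lessapprox N^{-1/3}$. We evaluate the monomials with $\zeta$ in place of $x$, writing $\kappa_j$ for the cumulants of $\zeta_t$.

- *Degree one.* The expectation is $\mathbb EQ_m\lessapprox N^{-4/3}$.
- *Degree two.* Up to an error $\lessapprox N^{-7/6}$, the expectation is $2T^{-2}\operatorname{Tr}BB'+\kappa_4\sum_tB_{tt}B'_{tt}$. Since $\sum_t|B_{tt}|\lessapprox N^{3/4}$, the second term times its coefficient is $\lessapprox N^{-3/2+3/4-1/3}=N^{-13/12}$.
- *Degree three.* By Hölder's inequality, terms with one, two or three factors $Q'$ contribute $\lessapprox N^{-7/6}$, $N^{-13/12}$ and $N^{-4/3}$, respectively. Write $B_o$ for the off-diagonal part of $B$. The remaining term has expectation
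$$8\kappa_2^3\operatorname{Tr}B_oB'_oB''_o+4\kappa_3^2\sum_{s\ne t}B_{st}B'_{st}B''_{st}.$$
Since $\kappa_3^2\lesssim N^{-5/2}$, this equals $8T^{-3}\operatorname{Tr}B_oB_o'B_o''$ up to an error $\lessapprox N^{-7/6}$.

The main terms do not depend on the law of $\zeta$, and they are $\lessapprox N^{-2/3}$. By (2.6), the values of $\mathbb E\Phi(\Gamma)$ for two light vectors differ by $\lessapprox N^{-13/12}$. The sum over all light rows is $o(1)$.

*Step 2: heavy rows.* Let $y_1,\dots,y_m$ be independent heavy vectors, with $m\le N^{1/2+4\delta}$. Let $\mathcal A_i$ be the event that $(y_1,\dots,y_i)$ is admissible. Let $F_i$ be the observable built from these $i$ vectors and $N-i$ Gaussian light vectors.

To compare $F_i$ with $F_{i-1}$, work on $\mathcal A_{i-1}$ and take $Y=(y_1,\dots,y_{i-1})$. Step 1 shows that $\mathbb E[F_{i-1}-\Phi(\langle G\rangle);\mathcal A_{i-1}]\lessapprox N^{-2/3}$ in modulus.

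Now let $\Xi=\mathbf y_i^\top G\mathbf y_i-\langle G\rangle$. As $y_i$ is independent of $G$, we may include the columns of $\mathbf y_i$ in $\mathcal V$. We also include $T^{-1/2}(\mathbf 1,0)$ and $T^{-1/2}(0,\mathbf 1)$. Then $|\Xi|\lesssim1$ and $|\operatorname{Im}\Xi|\lesssim\psi$. By (3.2), the mean of $\Xi$ over $y_i$ is $O(N^{-1})$. By (3.2), (3.7) and the trace norm bound in Lemma 3.3, we have $\mathbb E|\Xi|\lessapprox N^{-1/4}$.

On $\mathcal A_i$, Lemma 3.3 gives $\Xi=O(c_1)$. So by (4.1), the first order Taylor expansion of $\Phi$ has error $O(\psi|\Xi|)$. On $\mathcal A_{i-1}\setminus\mathcal A_i$, both $F_i$ and this Taylor polynomial are bounded. Therefore
$$\big|\mathbb E[F_i;\mathcal A_i]-\mathbb E[F_{i-1};\mathcal A_{i-1}]\big|\lesssim N^{-7/12+C\delta}+\mathbb P(\mathcal A_{i-1}\setminus\mathcal A_i).$$
Sum over $i\le m$, and average over $m$. The total is $O(N^{-1/12+C\delta})+o(1)$ by Lemma 3.2. ∎

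## 5. Necessity of the tail condition

In this section we assume only $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$.

**Lemma 5.1.** *The distance from the level series $(X_{i,t-1})_t$ to the span of $N-2$ other level series is $O_{\mathbb P}(\sqrt T)$.*

*Proof.* The $j$th singular value of the summation operator is $O(T/j)$. Remove its $\varepsilon N$ largest singular directions. The remaining part of the matrix of $N-1$ level series has expected squared Hilbert–Schmidt norm $O(NT/\varepsilon)$. So with probability at least $1-\varepsilon$, all but $2\varepsilon N$ singular values of that matrix are at most $C_\varepsilon\sqrt T$.

Let $P$ project onto the corresponding left singular vectors. Then $P_{ii}\ge1/2$ for all but $4\varepsilon N$ indices. For these indices, the combination of series with coefficient vector $Pe_i/P_{ii}$ shows that the distance is at most $2C_\varepsilon\sqrt T$. The series are exchangeable, so the lemma follows. ∎

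**Lemma 5.2.** *Let $P_n$ project onto the orthogonal complement of $\{L^j\xi_i:i\le n,\ 1\le j<k\}$, and let $p_n=1-(k-1)n/T$. Uniformly in $n\le N$,*
$$a_n:=\frac1T\sum_t\sum_{|j|\le2k}\mathbb E\big|(P_n)_{t,t+j}-p_n\mathbf 1_{j=0}\big|\to0.$$

*Proof.* Let $W=T^{-1/2}(L\xi_{n+1},\dots,L^{k-1}\xi_{n+1})$. A truncation shows that $\mathbb E|\xi_1^\top B\xi_1-\operatorname{Tr}B|=o(T)$, uniformly over $\|B\|\le1$. Thus
$$\mathbb E|W^\top P_nW-p_nI|\le o(1)+Ca_n.$$
The matrix $P_n-P_{n+1}$ is the projection onto the range of $P_nW$. In trace norm it differs from $P_nWW^\top P_n/p_n$ by $O(|W^\top P_nW-p_nI|)$. The conditional mean of $P_nWW^\top P_n$ is $(k-1)P_n/T$.

So the increment of $P_n/p_n$ is a martingale difference, plus an error of expected trace norm $o(1)+O(a_n)$. The entries of the martingale differences, multiplied by $T$, are uniformly integrable, because the squares of normalized linear forms in $\xi_{n+1}$ are. Hence each entry of the martingale tends to zero in $L^1$, uniformly. This gives $a_n\le o(1)+CT^{-1}\sum_{l<n}a_l$, and Gronwall's inequality finishes the proof. ∎

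*Proof of Theorem 1.3.* Fix $\lambda<1$, and then a large constant $a$. Since (1.2) fails, there is a subsequence along which
$$p:=\mathbb P(|\xi|>a\sqrt T)\ge c_aN^{-3/2}.$$
Let $Q$ count the triples $(i,i',t)$, with $i\neq i'$ and $1\le t\le T-3k$, such that $|\xi_{it}|$ and $|\xi_{i',t+k}|$ both exceed $a\sqrt T$. Then $\mathbb EQ\asymp N^3p^2$, and
$$\mathbb EQ^2\le(\mathbb EQ)^2+\mathbb EQ+CN^4p^3\le C_a(\mathbb EQ)^2.$$

Condition on a given triple being counted. We may write $\xi_i=se_t+\xi_i^\circ$ and $\xi_{i'}=s'e_{t+k}+\xi_{i'}^\circ$, where the circled rows are unconditioned i.i.d. rows. With probability $1-o(1)$ we have $|s|,|s'|\ge a\sqrt T/2$. So
$$L^j\xi_i/s=e_{t+j}+O_{\mathbb P}(1/a),\qquad L^j\xi_{i'}/s'=e_{t+k+j}+O_{\mathbb P}(1/a).\tag{5.1}$$

Divide the two level series by $s$ and $s'$ and subtract them. The two jumps contribute $e_{t+1}+\dots+e_{t+k}$. By Lemma 5.1, the rest is within $O_{\mathbb P}(1/a)$ of the span of the other level series. Subtracting the $k-1$ lags of $\xi_i/s$, we find that the series $u=\xi_{i'}/s'\in U_0$ satisfies
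$$\operatorname{dist}(u,U_1)=O_{\mathbb P}(1/a).$$

Next, project $e_{t+1},\dots,e_{t+2k-1}$ away from $\mathcal D_0$ and from the lags of the other $N-2$ rows. This projection differs from the one in Lemma 5.2 by bounded rank. So for all but $o(T)$ values of $t$, the Gram matrix of the projected vectors is $p_NI+o_{\mathbb P}(1)$, where $p_N\ge2/(k+1)$. Together with (5.1), this gives
$$\operatorname{dist}(u,Z)\ge c-O_{\mathbb P}(1/a).$$

Since $\lambda_1\ge1-\operatorname{dist}(u,U_1)^2/\operatorname{dist}(u,Z)^2$, we get $\mathbb E[Q;\lambda_1>\lambda]\ge\frac12\mathbb EQ$ when $a$ is large. By the Cauchy–Schwarz inequality, $\mathbb P(\lambda_1>\lambda)\ge1/(4C_a)$ along the subsequence. ∎

## 6. Solution of the deterministic equation

We prove Lemma 3.1. Note that $\gamma$ lies in a compact subset of $(0,1/2)$.

### 6.1. The equation without lags

For a complex parameter $w$, set
$$\tau=(1+\gamma)w-2\gamma,\quad z=\frac{w(w-\gamma)}\tau,\quad q=\frac{w-2\gamma}{1-\gamma},\quad p=\frac{zq}w,\quad b=1-w,\quad\Sigma_1=\begin{pmatrix}p&q\\q&2q\end{pmatrix}.$$
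Direct calculation gives
$$w-q=\frac{\gamma(2-w)}{1-\gamma},\quad p-q=\frac{\gamma qb}\tau,\quad1-z=\frac{(1-\gamma)qb}\tau,\quad2p-q=\frac{(1-\gamma)qw}\tau=2z-\frac{w^2}\tau.\tag{6.1}$$
We have $z'(w)=((1+\gamma)w^2-4\gamma w+2\gamma^2)/\tau^2$. Its larger zero is
$$w_+=\frac{\gamma(2+\sqrt{2-2\gamma})}{1+\gamma}\in(2\gamma,1).$$
At $w_+$ we have $z=\lambda_+$, and the quantities $z''$, $\tau$, $q$, $b$ and $z-p$ are positive and bounded away from zero. From now on $w$ is close to $w_+$.

Let $M_1=(A(z)+\Sigma_1\otimes I)^{-1}$. Replace $L$ by its Fourier multiplier $\omega$, with $|\omega|=1$, and put $d=\omega-1$. Using $d+\bar d=-|d|^2$ and (6.1), we find
$$M_1(\omega)=\frac1{Q(\omega)}\begin{pmatrix}|d|^2-2q&q+d\\q+\bar d&z-p\end{pmatrix},\qquad Q(\omega)=-\det M_1(\omega)^{-1}=\frac q\tau(1-b\omega)(1-b/\omega).$$
Write $M_1(\omega)=\sum_jC_j\omega^j$, so that $C_{-j}=C_j^\top$. The Fourier coefficients of $1/Q$ are $I_0b^{|j|}$, where $I_0=\tau/(qw(2-w))$. By (6.1),
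$$C_0=I_0(w-q)\begin{pmatrix}2&-1\\-1&z/w\end{pmatrix}=\gamma\Sigma_1^{-1}.\tag{6.2}$$

### 6.2. Adding the lags

For $j\ge1$ we have $C_j=b^{j-1}C_1$, where $C_1$ is a multiple of the numerator of $M_1$ continued to $\omega=1/b$. That numerator is singular, so $C_1$ has rank at most one.

By the second identity in (6.1), $\operatorname{Tr}\Sigma_1M_1(\omega)-\gamma$ is a constant multiple of $1/Q$. Its mean is $\gamma$ by (6.2), so $\operatorname{Tr}\Sigma_1C_1=b\gamma$. Thus $R=C_1C_0^{-1}$ has rank one and trace $b$. It follows that $C_j=R^jC_0$ for all $j\ge0$.

Summing the Fourier series gives
$$M_1(\omega)=(1-R\omega)^{-1}J\,(1-R^\top/\omega)^{-1},\qquad J=C_0-RC_0R^\top.$$
In particular $J$ has a bounded inverse. The block Toeplitz matrix $\mathcal T=(C_{i-j})_{0\le i,j<k}$ has the form of an autoregressive covariance. Its inverse is the bilinear form
$$u_0^\top C_0^{-1}u_0+\sum_{j=1}^{k-1}(u_j-Ru_{j-1})^\top J^{-1}(u_j-Ru_{j-1}).$$
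The multiplier of $\mathcal S(X)$ is $\sum_{i,j}X_{ij}\omega^{i-j}$. Hence
$$\mathcal S(\mathcal T^{-1})=C_0^{-1}\otimes I+(k-1)M_1^{-1}.$$
Put $\beta=N/(\gamma T)$, $M=\beta M_1$ and $g=\beta\mathcal T$. Then
$$A(z)+\tfrac NT\mathcal S(g^{-1})=\big(1+(k-1)\gamma\big)M_1^{-1}=M^{-1}.$$
Averages over the $T$th roots of unity differ from integrals by $O(e^{-cN})$, so $\langle M\rangle=g+O(e^{-cN})$.

### 6.3. Signs at the edge

Choose the solution $w$ of $z(w)=z_0$ with $\operatorname{Im}w<0$. Then $|w-w_+|\asymp-\operatorname{Im}w\asymp\rho$. Let $M_+$ and $g_+$ be the values at $w_+$.

At $w_+$ we have $q'>0$ and $(2p-q)'=2\gamma^2/\tau^2>0$, so $\Sigma_1'$ is positive definite. Since $z'(w_+)=0$, the derivative $M_1'=-M_1\Sigma_1'M_1$ is negative definite there, and so is $g'$. Therefore $\operatorname{Im}g\asymp\rho I$.

Finally, at $w_+$ the form $M_1^{-1}$ equals $-(z-p)|f|^2$ on $(f,0)$, and it equals $\frac{qb}\tau|Dh|^2+2q|h|^2$ on $(Dh,h)$. This proves Lemma 3.1. ∎

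## 7. Estimates for the heavy rows

*Proof of Lemma 3.2.* Let $y$ be a heavy vector and let $s=\mathbf 1^\top y$. Given that $\xi_{11}$ is large, $|s|$ is at most $1$ plus the modulus of the self-normalized sum of the other entries. That sum has a bounded second moment. A union bound over the position of a large entry gives $\mathbb Es^2\lesssim1$. By exchangeability this proves the first part of (3.2). In particular $\|\mathbb Eyy^\top\|\lesssim N^{-1}$.

Averaging over permutations of the coordinates of $y$ gives, for $j\not\equiv0\pmod T$,
$$\mathbb E(y^\top L^jy)^2\lesssim T^{-1}+T^{-2}\mathbb Es^4\lesssim N^{-1}.$$
Here we used $s^2\le T$.

Condition on the number $m$ of heavy rows, which is at most $N^{1/2+4\delta}$ with probability $1-o(1)$. Let $K^{(j)}=Y^\top L^jY-\mathbf 1_{j=0}I$. Each entry of $K^{(j)}$ has second moment $O(N^{-1})$. For each matrix $B$ in the definition of admissibility,
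$$\mathbf Y^\top B\mathbf Y-I\otimes\langle B\rangle=\sum_{|j|\le T/2}K^{(j)}\otimes B_j,\qquad|B_j|\lesssim e^{-c|j|}.$$
This proves the second part of (3.2). By Markov's inequality, it also proves the Hilbert–Schmidt condition.

Since $\|K^{(j)}\|\le1+\|K^{(0)}\|$, it remains to show that $\|K^{(j)}\|\to0$ in probability for each fixed $j$. The diagonal has expected squared Hilbert–Schmidt norm $O(m/N)$. Let $K$ be the off-diagonal part. Independence and the bound on $\mathbb Eyy^\top$ give
$$\mathbb E\sum_{a\ne c}(KK^\top)_{ac}^2+\mathbb E\sum_a\sum_{b\neq b'}K_{ab}^2K_{ab'}^2\lesssim\frac{m^4}{N^3}+\frac{m^3}{N^2}=o(1).$$
It follows that $\|K\|^2\le\max_{a\ne b}K_{ab}^2+o_{\mathbb P}(1)$.

We bound this maximum over all pairs of the $N$ rows, without conditioning. All rows satisfy $|\xi_a|^2\ge T/4$ with overwhelming probability. Let $\xi'=\xi\mathbf 1(|\xi|\le\sqrt T)$. By (1.2), $\mathbb E\xi'=O(T^{-1})$ and $\mathbb E(\xi')^8=o(T^{5/2})$. Rosenthal's inequality gives
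$$\mathbb E\Big|T^{-1}\sum_t\xi'_{at}\xi'_{b,t-j}\Big|^8=o(T^{-2}),$$
which allows a union bound over the pairs.

Now fix $u>0$. By (1.2), the following two statements hold with probability $1-o(1)$. Each row has at most one entry of modulus above $\sqrt T$. There are no $a\ne b$ and $t$ with $|\xi_{at}|>\sqrt T$ and $|\xi_{b,t\pm j}|>u\sqrt T$. On this event, the entries removed by the truncation contribute at most $4u$ to each $K_{ab}$. Since $u$ is arbitrary, the proof is complete. ∎

*Proof of Lemma 3.3.* The inverse of $A(z_0)+\frac{n_*}T\mathcal S(\Sigma)$ on the whole space is
$$M+\frac mTM\mathcal S(\Sigma)M+O\Big(\frac1N+\frac{m^2}{N^2}\Big).$$
By admissibility, $\mathbf Y$ and $(\mathbf Y^\top M\mathbf Y)^{-1}$ are bounded. The Schur complement formula gives (3.3), and with it the bounds on $\|G_0\|$, $\|G_0-M\|_1$ and $[G_0-M]$. The matrix being inverted has imaginary part $O(\rho)$, so $\|\operatorname{Im}G_0\|\lesssim\rho$. The last assertion of the lemma also follows from (3.3).

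To estimate $\langle G_0\rangle$, let $B=M\mathcal S(X)M$. By (3.1),
$$\operatorname{Tr}X(\langle G_0\rangle-g)=\frac mT\operatorname{Tr}\Sigma\langle B\rangle-\frac1T\operatorname{Tr}(\mathbf Y^\top M\mathbf Y)^{-1}\mathbf Y^\top B\mathbf Y+O(N^{-1+8\delta}).$$
By the Hilbert–Schmidt condition, the first two terms cancel up to $O(\sqrt m\,N^{-1+5\delta})$. ∎

## 8. Proof of the local law

### 8.1. A roadmap

For $0\le n\le n_*$ let $H_n=\ker\mathbf Y^\top\cap\bigcap_{i\le n}\ker\mathbf x_i^\top$, and put
$$t_n=\frac{n_*-n}T,\qquad A_n=A(z_0)+t_n\mathcal S(\Sigma),\qquad\eta_n=\rho(t_n+\rho),\qquad\Psi_n^2=\frac\rho{N\eta_n}.$$
Let $G_n$ be the inverse of $A_n$ on $H_n$. This sequence runs from $G_0$ to $G(z_0)$. At each step, the change in $A_n$ cancels the mean effect of the new constraints to leading order. We first prove a Ward inequality, and then control the entries and the average of $G_n$ up to a stopping time.

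We shall use that $N^{-1}\lesssim\Psi_n^2\le\rho^2N^{-15\delta}$, and that for $a>0$
$$\sum_n\Psi_n\lesssim\sqrt N,\qquad\sum_n\Psi_n^2\lesssim\log N,\qquad\sum_{l\le n}\Psi_l^2\eta_l^{-a}\lesssim\eta_n^{-a}.\tag{8.1}$$

### 8.2. Preliminary estimates

**Lemma 8.1.** *With overwhelming probability, $|Dh|\gtrsim|h|$ for every $h$ orthogonal to $x_1,\dots,x_{\lceil N/2\rceil}$.*

*Proof.* Let $\mathcal X$ be the matrix of these rows, scaled as in (2.5). Its norm is $O(1)$ with overwhelming probability.

Normalized linear forms in one row have bounded moments of order $5/2$. So the Paley–Zygmund and Chernoff inequalities give $\mathbb P(|\mathcal Xh|\le c)\le e^{-cN}$ for a fixed unit vector $h$. By a net argument, $\mathcal X$ is bounded below on the span of the $c'N$ lowest Fourier modes, if $c'$ is small.

Therefore every $h\in\ker\mathcal X$ has a fixed fraction of its norm in the other modes. On these modes $D$ is bounded below. ∎

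Put $W=-\operatorname{Im}\Sigma=\Sigma(\operatorname{Im}g)\Sigma^*=\Sigma^*(\operatorname{Im}g)\Sigma$. Then $W\asymp\rho I$ and $\mathcal S(W)\asymp\rho I$.

**Lemma 8.2** (Ward inequality). *Let $G$ be the inverse of $A_l$ on $H_n$, where $l\in\{n,n+1\}$. If $n\ge N/2$, assume the conclusion of Lemma 8.1. Then, for a small constant $c_0$,*
$$(t_l+c_0\rho)\,G^*\mathcal S(W)G\le(1+C\rho)\operatorname{Im}G+\rho^2I,\tag{8.2}$$
*and likewise for $G\mathcal S(W)G^*$. In particular $\|G\|\lesssim\eta_n^{-1}$.*

*Proof.* We have $\operatorname{Im}G=G^*(\rho^2\Pi+t_l\mathcal S(W))G$. This proves the claim when $t_l$ is bounded below by a constant.

If $t_l$ is small, then $n\ge N/2$. Let $(f,h)=Gv$, and test the defining equation of $G$ against $(0,h)$. This gives
$$|h|^2\lesssim|Dh|^2\lesssim|h|\,(|f|+t_l|h|+|v|).$$
Hence $G^*G\lesssim G^*\Pi G+I$, and (8.2) follows. The second version is the complex conjugate of the first. ∎

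### 8.3. One step of the flow

Write $|a|_\rho=|\operatorname{Re}a|+\rho^{-1}|\operatorname{Im}a|$, with real and imaginary parts taken entrywise. This norm is submultiplicative. We stop the process if the conclusion of Lemma 8.1 fails, or as soon as one of the following bounds fails:
$$\max_{v,w\in\mathcal V}|v^\top(G_n-G_0)w|_\rho\le N^{-\delta/2},\qquad[G_n-G_0]\le\chi,\qquad|\langle G_n\rangle-g|\le\frac{N^{6\delta}}{N\eta_n}.\tag{8.3}$$
They hold at $n=0$ by Lemma 3.3.

Consider a step before the stopping time, and abbreviate $\eta=\eta_n$, $\Psi=\Psi_n$ and $x=x_{n+1}$. Let $G$ now denote the inverse of $A_{n+1}$ on $H_n$, which is independent of $x$. Then $G-G_n=T^{-1}G\mathcal S(\Sigma)G_n$. By (8.2) and (8.3), for $v,w\in\mathcal V$,
$$|Gv|^2\lesssim N\Psi^2,\quad|v^\top(G-G_n)w|\lesssim\Psi^2,\quad|v^\top Gw|_\rho\lesssim1,\quad[G-M]\lesssim\chi,\quad|\langle G\rangle-g|\lesssim\Psi.$$

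Let $\Gamma=\mathbf x^\top G\mathbf x$, and let $\mathbb E_x$ denote expectation over $x$. Since $M$ has circulant blocks, Lemma 2.3 gives
$$(\mathbb E_x|\Gamma-g|^2)^{1/2}\lesssim\Psi+\nu^{1/2}\chi\lesssim N^{2\delta}\Psi.\tag{8.4}$$
It also gives, with overwhelming conditional probability,
$$|\Gamma-g|_\rho+\max_{v\in\mathcal V}|\mathbf x^\top Gv|_\rho\le N^{-3\delta/4}.\tag{8.5}$$
If (8.5) fails, we stop without taking the step. This changes the conditional moments below by $O(N^{-K})$.

When (8.5) holds, $\Gamma$ is invertible. By the Schur complement formula, the resolvent identity and (2.2),
$$G_{n+1}-G_n=\mathbb E_x\big[G\mathbf x\Sigma\mathbf x^\top G\big]-G\mathbf x\Gamma^{-1}\mathbf x^\top G+\mathcal E_n.\tag{8.6}$$
Here $\mathcal E_n$ does not depend on $x$, and $|v^\top\mathcal E_nw|\lesssim\Psi^2/(N\eta)$ for $v,w\in\mathcal V$.

### 8.4. Bounds on the entries

Applying (2.3) to matrices of rank one gives
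$$\mathbb E_x|\mathbf x^\top Gv|^2|\mathbf x^\top Gw|^2\lesssim\Psi^4+\nu\Psi^2\lesssim\nu\Psi^2,$$
$$\mathbb E_x|\mathbf x^\top Gv|^2|\operatorname{Im}\mathbf x^\top Gw|^2\lesssim\Psi^4+\nu\rho^2\Psi^2.$$
Since $|\operatorname{Im}\Gamma^{-1}|\lesssim\rho$, these bound the conditional variances of the increment of $v^\top G_nw$ and of its imaginary part. By (8.5), the increments are $O(N^{-3\delta/2})$ in the norm $|\cdot|_\rho$. Freedman's inequality and (8.1) show that the martingale part is $\prec N^{-3\delta/2}$ in this norm.

Apart from $\mathcal E_n$, the drift is $\mathbb E_x[v^\top G\mathbf x(\Sigma-\Gamma^{-1})\mathbf x^\top Gw]$. By (8.4), its sum over all steps has modulus at most
$$C\sum_n\nu^{1/2}\Psi_n(\Psi_n+\nu^{1/2}\chi)\lesssim\nu^{1/2}\log N+N^{-\delta}\chi=o(\chi).$$
For the imaginary part of the drift, at least one of the three factors contributes its imaginary part. We use (8.4) if it is an outer factor and (8.5) if it is the middle one. The sum is at most
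$$C\sum_n\Big((\Psi_n^2+\nu^{1/2}\rho\Psi_n)N^{2\delta}\Psi_n+\rho N^{-3\delta/4}\Psi_n^2\Big)=o(\rho N^{-\delta/2}).$$
The terms $\mathcal E_n$ add $O(\rho N^{-15\delta})$ in total. So the first bound in (8.3) does not fail, with overwhelming probability. For the stopped process, the same estimates give
$$\mathbb E|v^\top(G_n-G_0)w|^2\lesssim\chi^2.\tag{8.7}$$

For the second bound in (8.3), regard the entries appearing in $[\,\cdot\,]$ as one vector. Its total drift is $o(\chi)$, and its total conditional variance is $O(\nu\log N)$. By (8.2) and (8.5), $\|G\mathbf x\|^2\lesssim N\Psi^2$ and $\|G\mathbf x\|_{\max}\le1$. Hence its increments are $O(\Psi)$. Freedman's inequality gives $[G_n-G_0]=o(\chi)$ with overwhelming probability.

### 8.5. Bound on the average

By (3.1), the entries of $\langle G\mathbf x\Gamma^{-1}\mathbf x^\top G\rangle$ are bilinear in $\Gamma^{-1}$ and in the matrices $T^{-1}\mathbf x^\top G\mathcal S(X)G\mathbf x$, where $X$ is a matrix unit. These matrices have mean $O(\Psi^2)$. By (2.3), their variance is
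$$O\Big(\frac{\Psi^2+\nu\rho^2}{(N\eta)^2}\Big)=O\Big(\frac{\Psi^2}{(N\eta)^2}\Big).$$
Insert $\Sigma-\Gamma^{-1}=\Sigma(\Gamma-g)\Sigma+O(|\Gamma-g|^2)$ into (8.6) and use (8.4). For $e_n=\langle G_n\rangle-g$ we obtain
$$\mathbb E_x[e_{n+1}-e_n]=\mathcal L(e_n)+O\Big(\frac{N^{4\delta}\Psi^2}{N\eta}\Big),\qquad\mathcal L(X)=\frac1T\big\langle G\mathcal S(\Sigma X\Sigma)G\big\rangle.\tag{8.8}$$
The increment has conditional variance $O(N^{4\delta}\Psi^2/(N\eta)^2)$ and size $O(1/(N\eta))$. So the martingale part of $e_n$ is $\prec N^{2\delta}/(N\eta_n)$.

The linear term needs a sharp constant. Use the norm $\|X\|_W=\rho\|W^{-1/2}\Sigma X\Sigma W^{-1/2}\|$, which is comparable to $|X|$. Write $\langle\cdot\rangle$ and $\mathcal S$ as expectations, as in their definitions. The Cauchy–Schwarz inequality then gives
$$T^2\|\mathcal L(X)\|_W^2\le\|X\|_W^2\,\big\|W^{-1/2}\Sigma\langle G\mathcal S(W)G^*\rangle\Sigma^*W^{-1/2}\big\|\,\big\|W^{-1/2}\Sigma^*\langle G^*\mathcal S(W)G\rangle\Sigma W^{-1/2}\big\|.$$
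We have $\operatorname{Im}\langle G\rangle\le(1+O(N^{-\delta}))\operatorname{Im}g$. By (8.2) and the definition of $W$,
$$\|\mathcal L(X)\|_W\le\frac{1+O(N^{-\delta})}{T(t_{n+1}+c_0\rho)}\,\|X\|_W.$$

The growth factor between steps $l$ and $n$ is therefore $O(\eta_l/\eta_n)$. Also $|e_0|\lesssim1/(N\eta_0)$ by Lemma 3.3. Gronwall's inequality and (8.1) give
$$|e_n|\prec\frac{N^{4\delta}}{N\eta_n}+\sum_{l<n}\Psi_l^2\,\frac{\eta_l}{\eta_n}\,\frac{N^{4\delta}}{N\eta_l}\prec\frac{N^{4\delta}}{N\eta_n}.$$
This improves the third bound in (8.3). With overwhelming probability the process is never stopped, and we let $\Omega$ be this event.

### 8.6. Proof of Theorem 3.4

On $\Omega$ every $\Gamma$ is invertible, and so is $\mathbf Y^\top\mathbf Y$. This gives the codimension of $H$. Lemma 8.1 gives the injectivity of $D$.

We return to the notation $G=G_H$. At $z=z_0$, the estimates (3.4), (3.5) and (3.7) follow from (8.2), (8.3) and (8.7), with $\rho$ in place of $\psi$. Moreover $|G(z_0)v|^2\lesssim\rho^{-1}$ for $v\in\mathcal V$. The left side of (3.6) equals $\rho^2\operatorname{Im}\operatorname{Tr}\Pi G(z_0)$, which is $O(N\rho^3)=O(N^{15\delta})$.

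For general $z$, use the identities
$$G(z)-G(z_0)=(z-z_0)G(z)\Pi G(z_0)=(z-z_0)G(z_0)\Pi G(z).$$
Since $\|\Pi G(z)\Pi\|\le\eta_*^{-1}$, the first gives $|\Pi G(z)v|\lesssim N^{20\delta}\rho^{-1/2}$. Since $\|G(z_0)\|\lesssim\rho^{-2}$, the second gives the same bound for $|G(z)v|$. Consequently, for $v,w\in\mathcal V$,
$$|v^\top(G(z)-G(z_0))w|\lesssim N^{20\delta}\rho=\psi.$$
As $\psi\le\chi$, all the stated estimates follow. ∎
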